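\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inv}{^{-1}}
\newcommand{\pann}{{}^\perp}
\newcommand{\mx}{\otimes_{\max}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Test algebras for nuclearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large ideals of the Fourier-Stieltjes algebra of a free group are used to construct completely positive maps into noninjective von Neumann algebras. The main application is that every exact $C^*$-algebra with the local lifting property is nuclear, which settles a problem going back to Kirchberg; local reflexivity suffices in place of exactness. It is also shown that a $C^*$-algebra is nuclear as soon as its tensor product with $C^*_r(\F_2)$, or with the Calkin algebra, has a unique $C^*$-norm, and that the reduced $C^*$-algebra of a nonamenable discrete group never has the local lifting property.
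\end{abstract}
\maketitle

\section{Introduction}

In \cite{Kir}, in the course of his work on extensions that are not semisplit, Kirchberg characterized two weak forms of nuclearity by tensoring with a single algebra. A $C^*$-algebra $A$ has the local lifting property (LLP) exactly when $A\odot B(\ell^2)$ has a unique $C^*$-norm, and it has the weak expectation property (WEP) exactly when $A\odot C^*(\F_\infty)$ does. He conjectured that every $C^*$-algebra is QWEP, that is, a quotient of one with the WEP, and he showed that for QWEP algebras the LLP implies the WEP.

Exact algebras are locally reflexive, and a locally reflexive algebra with the WEP is nuclear \cite{EH}. So the conjecture predicted that \emph{every exact $C^*$-algebra with the LLP is nuclear}. This is a converse, within the class of exact algebras, to the Choi-Effros lifting theorem \cite{CE}. In view of \cite{Lan}, the conjecture also predicted that \emph{the reduced $C^*$-algebra of a discrete group $G$ has the LLP only if $G$ is amenable}. See \cite{Oza,PisBook} for accounts of this circle of problems.

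The QWEP conjecture was refuted in \cite{MIP}, and this left both predictions undecided. To our knowledge, the first has been available only for QWEP algebras, and the second only for groups with a nonamenable hyperlinear subgroup. Both arguments descend from \cite{Was} and need matrix models for the algebra under study. Meanwhile Pisier \cite{PisWEP} constructed a nonnuclear algebra with both the WEP and the LLP. Thus, of the three pairs formed from exactness, the WEP and the LLP, one was known to force nuclearity, one was known not to, and one remained.

In this paper we prove both predictions. We use the language of large ideals from the work of Kaliszewski, Landstad and Quigg on coaction functors \cite{graded,KLQ}, which builds on \cite{BG}. Those authors attach to each ``large'' ideal $E$ of the Fourier-Stieltjes algebra $B(G)$ a quotient $C^*_E(G)$ of $C^*(G)$ that still carries a coaction, and they decide which maps descend to such quotients by means of the associated $B(G)$-module structure. We work with a free group $G$ represented in an arbitrary finite von Neumann algebra. The coaction bounds minimal tensor norms from above. The module action damps the representation until it descends to a completely positive map on $C^*_E(G)$, and this bounds maximal tensor norms from below. If the von Neumann algebra is not injective, so little damping is needed that the lower bound exceeds the upper one. Matrix models are then required only for the free group.

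Section~\ref{prelim} collects the results that we quote, and in Section~\ref{maps} we construct the completely positive maps (Proposition~\ref{damp}).

In Section~\ref{tests} we study \emph{test algebras}, namely algebras $B$ such that $A$ is nuclear whenever $A\odot B$ has a unique $C^*$-norm. Theorem~\ref{Ep test} says that $C^*_r(\F_2)$ is a test algebra, as is each of the Brown-Guentner algebras $C^*_{\ell^p}(\F_2)$ with $2\le p<\infty$. Corollary~\ref{calkin} adds the Calkin algebra. The closest earlier results that we know are the characterizations of injectivity and nuclearity by completely bounded maps in \cite{H85,PisSim}, the second of which also uses the generators of a free group, and Kavruk's finite-dimensional operator system that detects nuclearity \cite{Kav}. Completely bounded maps need not be bounded for maximal tensor norms, which is why we need completely positive ones.

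Section~\ref{lifting} contains the main result, Theorem~\ref{main}: a $C^*$-algebra is nuclear if and only if it is locally reflexive and has the LLP. By the recent example in \cite{ZD}, local reflexivity is a strictly weaker hypothesis than exactness.

In Section~\ref{groups} we show that $C^*_r(G)$ has the LLP only for amenable $G$ (Theorem~\ref{group thm}). No exactness or local reflexivity is assumed there, and a matrix-valued damping function takes its place. That section ends with some questions. Two probabilistic lemmas are deferred to Appendix~\ref{random}.

\section{Preliminaries}\label{prelim}

Our general reference is \cite{BO}. All groups denoted by $G$ are discrete. We write $\odot$, $\otimes$ and $\mx$ for the algebraic, minimal and maximal tensor products, $\BB$ for $B(\ell^2)$, and $\tr$ for the normalized trace on a matrix algebra $M_k$. The abbreviations ucp and ccp stand for unital and for contractive completely positive. The free group $\F_n$ has generators $g_1,\dots,g_n$. Its \emph{letters} are the $2n$ elements $g_i^{\pm1}$, and $|w|$ is the length of the reduced word $w$.

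\subsection*{Tensor norms}

We call $(A,B)$ a \emph{nuclear pair} if $A\mx B=A\otimes B$. In that case $(M_k(A),B)$ is a nuclear pair too. We use the following standard facts.
\begin{enumerate}
\item[(T1)] $A$ is nuclear if and only if $A^{**}$ is injective (Connes and Choi-Effros; see \cite[Chapter~9]{BO}).
\item[(T2)] $A$ has the LLP if and only if $(A,\BB)$ is a nuclear pair (\cite{Kir}; see \cite[Chapter~13]{BO}). The reader may take this as the definition.
\item[(T3)] Every exact $C^*$-algebra $A$ is \emph{locally reflexive}: for each finite-dimensional operator space $V$, the unit ball of $A\otimes V$ is weak* dense in that of $A^{**}\otimes V$ (Kirchberg; see \cite[Chapter~9]{BO}).
\item[(T4)] If $N$ is a von Neumann algebra and $\beta:A\to N$ and $\Phi:B\to N'$ are ccp, then $a\otimes b\mapsto\beta(a)\Phi(b)$ extends to a ccp map on $A\mx B$ \cite[Section~3.5]{BO}.
\end{enumerate}

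\subsection*{Tracial von Neumann algebras}

A \emph{tracial von Neumann algebra} is a von Neumann algebra $N$ with a faithful normal tracial state $\tau$. We let it act on $L^2(N,\tau)$, with trace vector $\Omega$ and canonical conjugation $J$. The vector $\Omega$ also makes $N'=JNJ$ a tracial von Neumann algebra, and
\begin{equation}\label{J}
JuJ\,\Omega=u^*\Omega\qquad\text{for }u\in N.
\end{equation}
For a tuple $u=(u_1,\dots,u_n)$ of unitaries put
\[
r(u)=\Bigl\|\sum_{i=1}^n u_i\otimes\overline{u_i}\Bigr\|,
\]
the norm being that of $N\otimes\overline N$. Replacing each $u_i$ by $Ju_iJ$ does not change $r(u)$. For the tuple of all $n^m$ products $u_{i_1}\cdots u_{i_m}$, the value of $r$ is at most $r(u)^m$.

The next result is due to Connes \cite{Con} for factors and to Haagerup \cite[Lemma~2.2]{H85} in general.

\begin{thm}\label{CH}
If a finite von Neumann algebra $N$ is not injective, then there are a nonzero central projection $z$ and unitaries $u_1,\dots,u_n$ of $zN$ with $r(u)<n$.
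\end{thm}

We write $L(G)$ for the von Neumann algebra of the regular representation $\lambda$. Its predual is the Fourier algebra $A(G)$.

\begin{lem}\label{expect}
Let $B$ be a unital $C^*$-algebra with a tracial state $\varphi$, and let $z_1,\dots,z_n\in B$ be unitaries such that $\varphi(w(z_1,\dots,z_n))=0$ for every nontrivial $w\in\F_n$. Then there is a ucp map $\Theta:B\to L(\F_n)$ with $\Theta(z_i)=\lambda(g_i)$ for all $i$.
\end{lem}

\begin{proof}
The GNS representation of $\varphi$ generates a tracial von Neumann algebra, in which the images of the $z_i$ generate a copy of $L(\F_n)$. Follow this representation by the trace-preserving conditional expectation onto that copy.
\end{proof}

\subsection*{Large ideals}

As in \cite{KLQ}, an ideal $E$ of $B(G)=C^*(G)^*$ is \emph{large} if it is nonzero, translation invariant and weak* closed, and then $C^*_E(G)=C^*(G)/\pann E$. The comultiplication $\delta_G:s\mapsto s\otimes s$ of $C^*(G)$ descends to a coaction
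\[
\delta_G^E:C^*_E(G)\to C^*_E(G)\otimes C^*(G).
\]
The $B(G)$-module structure of $C^*(G)$ is $f\cdot b=(\id\otimes f)(\delta_G(b))$. Thus $f\cdot s=f(s)s$ for $s\in G$, and $b\mapsto f\cdot b$ is ucp when $f$ is a state.

Let $2\le p<\infty$. A unitary representation is an \emph{$\ell^p$-representation} if the coefficient functions of the vectors in some dense subspace all lie in $\ell^p(G)$. This class is closed under direct sums and under tensoring with arbitrary representations. Hence the weak* closure $E_p$ of its space of coefficients is a large ideal. The norm of $C^*_{E_p}(G)$ is the supremum over all $\ell^p$-representations, so this is the algebra $C^*_{\ell^p}(G)$ of \cite{BG}.

Every positive definite function in $\ell^p(G)$ belongs to $E_p$, since its GNS representation is an $\ell^p$-representation. By Godement's theorem a positive definite function in $\ell^2(G)$ belongs to $A(G)$, and $C^*_{E_2}(G)=C^*_r(G)$.

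\section{Completely positive maps from large ideals}\label{maps}

We begin with the upper bound supplied by the coaction. The estimate for $E_p$ is due to Okayasu \cite{Oka}, using an argument of \cite{CHH}.

\begin{lem}\label{upper}
Suppose that $G$ contains $\F_n$, and let $E$ be a large ideal of $B(G)$. For all contractions $x_1,\dots,x_n$ on a Hilbert space $H$,
\[
\Bigl\|\sum_i x_i\otimes g_i\Bigr\|_{B(H)\otimes C^*_E(G)}
\le\Bigl\|\sum_i g_i\Bigr\|_{C^*_E(G)}.
\]
If $E=E_p$, the right-hand side is at most $2n^{1-1/p}$.
\end{lem}

\begin{proof}
Dilate each $x_i$ to a unitary on $H\oplus H$. These unitaries define a representation of $\F_n$, which we induce to a representation $\sigma$ of $G$. Then $x_i$ is the compression of $\sigma(g_i)$ to $H$. Up to the flip, $\sum_i\sigma(g_i)\otimes g_i$ is the image of $b=\sum_ig_i$ under the homomorphism $(\id\otimes\sigma)\circ\delta_G^E$. This proves the first assertion.

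Left convolution by $b$, or by $b^*$, has norm $n$ on $\ell^1(G)$ and norm at most $2\sqrt n$ on $\ell^2(G)$ \cite{H79}. By Riesz-Thorin interpolation it has norm at most $c=2n^{1-1/p}$ on $\ell^{p'}(G)$, where $p'$ is the conjugate exponent. Let $\pi$ be an $\ell^p$-representation, and let $\xi$ be a vector whose coefficient $\phi=\langle\pi(\cdot)\xi,\xi\rangle$ is in $\ell^p(G)$. For all $m$,
\[
\langle\pi(b^*b)^m\xi,\xi\rangle\le\|(b^*b)^m\|_{p'}\|\phi\|_p\le c^{2m}\|\phi\|_p.
\]
So the spectral measure of $\pi(b^*b)$ at $\xi$ is supported in $[0,c^2]$. Such vectors are dense, and therefore $\|\pi(b)\|\le c$.
\end{proof}

Next we show that a single scalar function decides whether a map into a tracial von Neumann algebra descends to $C^*_E(G)$. The factor $M_k$ will not be needed until Section~\ref{groups}.

\begin{lem}\label{descend}
Let $(N,\tau)$ be a tracial von Neumann algebra, let $\Psi:M_k\otimes C^*(G)\to N$ be ucp, and put $\phi(s)=\tau(\Psi(1\otimes s))$.
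\begin{enumerate}
\item If $\phi$ belongs to a large ideal $E$, then $\Psi$ descends to a ucp map on $M_k\otimes C^*_E(G)$.
\item If $\phi\in\ell^2(G)$, then $\Psi$ descends to $M_k\otimes C^*_r(G)$ and extends to a normal ucp map on $M_k\otimes L(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
For positive $x\in M_k$ and $y\in N$, the functional $b\mapsto\tau(\Psi(x\otimes b)y)$ on $C^*(G)$ is positive and is dominated by $\|x\|\|y\|\phi$. It is therefore a coefficient of the GNS representation of $\phi$. So it lies in $E$ in case (1), and in $A(G)$ in case (2). The functionals $\tau(\cdot\,y)$ span a dense subspace of $N_*$, so the same conclusion holds for $b\mapsto\omega(\Psi(x\otimes b))$ for all $x\in M_k$ and $\omega\in N_*$.

In case (1) this says that $\Psi$ vanishes on $M_k\otimes\pann E$. In case (2) it says that $\omega\mapsto\omega\circ\Psi$ takes $N_*$ into the predual of $M_k\otimes L(G)$. The adjoint of this map is the required extension, and it is completely positive by the Kaplansky density theorem.
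\end{proof}

Our damping functions are those of Haagerup \cite{H79} when $k=1$, and those of Bo\.zejko \cite{Boz} in general. We include the short proof.

\begin{lem}\label{bozejko}
For each letter $t$ of $\F_n$ let $P_t\in M_k$ be a contraction, with $P_{t\inv}=P_t^*$. Then there is a ucp map $\psi:C^*(\F_n)\to M_k$ such that $\psi(t_1\cdots t_m)=P_{t_1}\cdots P_{t_m}$ for every reduced word $t_1\cdots t_m$.
\end{lem}

\begin{proof}
Define $\psi$ on $\F_n$ by this formula, with $\psi(1)=1$. Let $W_x$, for $x\in\F_n$, be isometries from $\C^k$ into a Hilbert space, with mutually orthogonal ranges. Define isometries $V_x$ recursively by $V_1=W_1$ and
\[
V_{xt}=V_xP_t+W_{xt}(1-P_t^*P_t)^{1/2}\qquad\text{when }|xt|=|x|+1.
\]
Given $x$ and $y$, write $x=zx'$ and $y=zy'$, where $z$ is their longest common prefix. The operators $V_z$, $V_x-V_z\psi(x')$ and $V_y-V_z\psi(y')$ have mutually orthogonal ranges. Hence
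\[
V_x^*V_y=\psi(x')^*\psi(y')=\psi(x\inv y).
\]
Thus $\psi$ is an operator-valued positive definite function, and so it extends to a ucp map.
\end{proof}

\begin{lem}\label{cogrowth}
Let $v_1,\dots,v_n$ be unitaries in a tracial von Neumann algebra $(N,\tau)$, and let $\pi$ be the representation of $\F_n$ with $\pi(g_i)=v_i$. Then
\[
\sum_{|w|=m}|\tau(\pi(w))|^2\le\bigl(2r(v)\bigr)^m\qquad\text{for all }m\ge0.
\]
\end{lem}

\begin{proof}
The sum $T=\sum_t\pi(t)\otimes\overline{\pi(t)}$ over all letters has norm at most $2r(v)$, and
\[
(\tau\otimes\overline\tau)(T^m)=\sum_{t_1,\dots,t_m}|\tau(\pi(t_1\cdots t_m))|^2.
\]
Discard the terms for which $t_1\cdots t_m$ is not reduced.
\end{proof}

\begin{prop}\label{damp}
Let $v_1,\dots,v_n$ be unitaries in a tracial von Neumann algebra $(N,\tau)$, and suppose that $G$ contains $\F_n$. Let $2\le p<\infty$ and $0<\theta\le1$ satisfy
\[
2r(v)\,\theta^p<1.
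\]
Then there is a ucp map $\Phi:C^*_{E_p}(G)\to N$ such that $\Phi(g_i)=\theta v_i$ for all $i$. If $p=2$, it extends to a ucp map on $L(G)$.
\end{prop}

\begin{proof}
By Lemma~\ref{bozejko}, $f(w)=\theta^{|w|}$ is a state of $C^*(\F_n)$. With $\pi$ as in Lemma~\ref{cogrowth}, the map $b\mapsto\pi(f\cdot b)$ is ucp on $C^*(\F_n)$. Compose it with the canonical conditional expectation $C^*(G)\to C^*(\F_n)$, which kills $G\setminus\F_n$, to get a ucp map $\Phi:C^*(G)\to N$ with $\Phi(g_i)=\theta v_i$.

The positive definite function $\phi=\tau\circ\Phi$ is zero off $\F_n$, and on $\F_n$ it is the product of $f$ and $\tau\circ\pi$. Since $|\tau\circ\pi|\le1$ and $p\ge2$, Lemma~\ref{cogrowth} gives
\[
\sum_{s\in G}|\phi(s)|^p\le\sum_{m\ge0}\theta^{pm}\bigl(2r(v)\bigr)^m<\infty.
\]
Thus $\phi\in E_p$, and Lemma~\ref{descend} applies.
\end{proof}

\begin{rem}
The function $f$ by itself lies in $\ell^p(\F_n)$ only for $\theta$ up to about $n^{-1/p}$. The proposition replaces $n$ by $r(v)$, which can be much smaller. Testing a positive definite function against the functions $\theta^{|w|}$ is the method of \cite{H79,Oka}. When $\pi$ is the regular representation of a quotient of $\F_n$, Lemma~\ref{cogrowth} is the easy half of the Grigorchuk-Cohen cogrowth criterion \cite{Coh}. We were led to the proposition by the percolation argument of Gaboriau and Lyons \cite{GL}, with $\theta^2$ in the role of the percolation parameter.
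\end{rem}

\section{Test algebras}\label{tests}

\begin{defn}
A $C^*$-algebra $B$ is a \emph{test algebra} if every $C^*$-algebra $A$ for which $(A,B)$ is a nuclear pair is nuclear.
\end{defn}

Proposition~\ref{damp} requires a trace, and $A$ may have none. We deal with this by the usual passage to the continuous core, as in \cite{H85,PisSim}.

\begin{defn}\label{subordinate}
A von Neumann algebra $N$ is \emph{subordinate} to a von Neumann algebra $M$ if $\id_N$ is in the point-weak* closure of the set of compositions
\[
N\overset{\alpha}{\longrightarrow}M_k(M)\overset{\beta}{\longrightarrow}N,
\]
where $k\ge1$, both maps are ccp, and $\beta$ is normal.
\end{defn}

\begin{lem}\label{reduce}
Let $M$ be a noninjective von Neumann algebra. There is a tracial von Neumann algebra $N$, subordinate to $M$, with the following property: for every $\epsilon>0$ there are $n\ge1/\epsilon$ and unitaries $u_1,\dots,u_n\in N$ such that $r(u)\le\epsilon n$.
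\end{lem}

\begin{proof}
Let $C$ be the crossed product of $M$ by the modular group of a faithful normal semifinite weight, and let $\gamma$ be the dual action of $\R$. By Takesaki's theorems \cite[Chapters X and XII]{Tak}, $C$ has a faithful normal semifinite trace, $C^\gamma\cong M$, and
\[
C\rtimes_\gamma\R\cong M\mathbin{\overline\otimes}B(L^2(\R)).
\]
Averaging $\gamma$ over an invariant mean gives a conditional expectation of $C$ onto $C^\gamma$, so $C$ is not injective.

Let $C$ act on $H$. The projections $e\in C$ of finite trace form a net increasing to $1$. If every $eCe$ were injective, with conditional expectation $F_e:B(eH)\to eCe$, then a point-weak* cluster point of the maps $T\mapsto F_e(eTe)$ would be a conditional expectation of $B(H)$ onto $C$. So some $eCe$ is not injective. By Theorem~\ref{CH}, after making $e$ smaller we may assume that the tracial von Neumann algebra $N=eCe$ contains a tuple of $n_0$ unitaries for which $r<n_0$. Necessarily $n_0\ge2$. For large $m$, the $n_0^m$ products of length $m$ in these unitaries form the required tuple.

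It remains to see that $N$ is subordinate to $M$. Realize $C\rtimes_\gamma\R$ in $C\mathbin{\overline\otimes}B(L^2(\R))$ in the usual way, and let $\iota$ be the canonical embedding of $C$. Slicing by a unit vector $\xi\in L^2(\R)$ gives a normal ucp map $S_\xi:C\rtimes_\gamma\R\to C$ with
\[
S_\xi(\iota(x))=\int_\R|\xi(t)|^2\gamma_{-t}(x)\,dt.
\]
This tends weak* to $x$ as the support of $\xi$ shrinks to $\{0\}$. By the isomorphism above, there are projections $Q_k$ increasing to $1$ in $C\rtimes_\gamma\R$ whose corners are isomorphic to $M_k(M)$. Define maps into and out of the $k$th corner by
\[
\alpha(x)=Q_k\iota(x)Q_k\qquad\text{and}\qquad\beta(y)=eS_\xi(y)e.
\]
Letting first $k\to\infty$ and then the support of $\xi$ shrink, we get $\beta(\alpha(x))\to x$ weak* for every $x\in N$.
\end{proof}

\begin{lem}\label{transfer}
Let $(A,B)$ be a nuclear pair, let $N$ be a tracial von Neumann algebra subordinate to $A^{**}$, and let $u_1,\dots,u_n\in N$ be unitaries. Suppose that $z_1,\dots,z_n\in B$ and $c,\theta>0$ satisfy:
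\begin{enumerate}
\item $\|\sum_ix_i\otimes z_i\|_{\min}\le c$ for all Hilbert space contractions $x_i$;
\item there is a ccp map $\Phi:B\to N'$ with $\Phi(z_i)=\theta Ju_iJ$ for all $i$.
\end{enumerate}
Then $\theta n\le c$.
\end{lem}

\begin{proof}
Let $\alpha$ and $\beta$ be as in Definition~\ref{subordinate}. Since $(M_k(A),B)$ is a nuclear pair, (T4) and (1) give
\[
\Bigl\|\sum_i\beta(a_i)\Phi(z_i)\Bigr\|\le c
\]
for all contractions $a_i\in M_k(A)$. The unit ball of $M_k(A)$ is weak* dense in that of $M_k(A^{**})$, and $\beta$ is normal. So the inequality holds for all contractions $a_i\in M_k(A^{**})$. Take $a_i=\alpha(u_i)$ and let $\beta\circ\alpha$ tend to $\id_N$. This gives $\theta\|\sum_iu_iJu_iJ\|\le c$. Finally, $\sum_iu_iJu_iJ\,\Omega=n\Omega$ by \eqref{J}.
\end{proof}

\begin{thm}\label{Ep test}
If $G$ contains $\F_2$ and $2\le p<\infty$, then $C^*_{E_p}(G)$ is a test algebra. In particular, a $C^*$-algebra $A$ is nuclear if and only if
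\[
A\mx C^*_r(\F_2)=A\otimes C^*_r(\F_2).
\]
\end{thm}

\begin{proof}
Suppose that $(A,C^*_{E_p}(G))$ is a nuclear pair and that $A$ is not nuclear. By (T1), Lemma~\ref{reduce} applies to $M=A^{**}$. Fix $\epsilon>0$, take $N$ and $u_1,\dots,u_n$ from that lemma, and put
\[
\theta=(4\epsilon n)^{-1/p}.
\]
Then $\theta\le1$ and $2r(u)\theta^p\le1/2$. Choose a copy of $\F_n$ in $G$, and let $z_i=g_i$. Condition (1) of Lemma~\ref{transfer} holds with $c=2n^{1-1/p}$, by Lemma~\ref{upper}. Condition (2) holds by Proposition~\ref{damp}, applied to the unitaries $Ju_iJ$ of $N'$. Hence $\theta n\le2n^{1-1/p}$, that is,
\[
(4\epsilon)^{-1/p}\le2.
\]
This is false for small $\epsilon$.
\end{proof}

\begin{rem}
The theorem does not extend to the large ideal $B(\F_2)$ itself, because $(\BB,C^*(\F_2))$ is a nuclear pair by a theorem of Kirchberg \cite[Chapter~13]{BO}. Taking $A=\BB$ or $A=C^*(\F_\infty)$ shows that $C^*_{E_p}(\F_2)$ has neither the LLP nor the WEP; compare \cite{RW}.
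\end{rem}

\begin{cor}\label{calkin}
Every unital $C^*$-algebra that has a tracial state and contains $C^*_r(\F_2)$ as a unital subalgebra is a test algebra. The Calkin algebra is also a test algebra.
\end{cor}

\begin{proof}
Let $B$ be an algebra of the first kind. We repeat the preceding proof with $p=2$, taking for $z_i\in B$ the generators of a copy of $\F_n$ in $\F_2$. Condition (1) of Lemma~\ref{transfer} is unchanged, since minimal tensor products respect inclusions. The trace of $B$ restricts to the canonical trace of $C^*_r(\F_2)$, as there is no other \cite{Pow}. So for condition (2) we may compose the map $B\to L(\F_n)$ of Lemma~\ref{expect} with the map $L(\F_n)\to N'$ of Proposition~\ref{damp}.

The algebra $D=\prod_dM_d/\bigoplus_dM_d$ has a tracial state, and it contains $C^*_r(\F_2)$ unitally by the theorem of Haagerup and Thorbj\o rnsen \cite{HT05}. Thus $D$ is a test algebra. It sits block-diagonally in the Calkin algebra $\mathcal Q$, and compression to the blocks induces a conditional expectation $\mathcal Q\to D$. Hence $A\mx D\to A\mx\mathcal Q$ is isometric, so $(A,D)$ is a nuclear pair whenever $(A,\mathcal Q)$ is.
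\end{proof}

\section{The local lifting property}\label{lifting}

The algebra $\BB$ is not a test algebra, since $C^*(\F_2)$ has the LLP. We will see that it does test von Neumann algebras for injectivity. There is a ucp map $\BB\to L(\F_n)$ sending unitaries $Z_i$ to the generators, but these lifts no longer satisfy the bound of Lemma~\ref{upper}. Lemma~\ref{models} restores that bound for one given tuple of coefficients, after cutting by a projection of trace at least $1/2$.

We call a functional $\rho$ on $M\odot\BB$ \emph{left normal} if $x\mapsto\rho(x\otimes b)$ is normal on $M$ for every $b\in\BB$.

\begin{thm}\label{normal}
A von Neumann algebra $M$ is injective if and only if every left normal positive functional on $M\odot\BB$ is continuous for the minimal norm.
\end{thm}

\begin{proof}
Injective algebras are semidiscrete, and so they have the stated property \cite{Con,EL}. Conversely, suppose that $M$ has this property and is not injective. Since $M_k(M)\odot\BB=M\odot M_k(\BB)$ and $M_k(\BB)\cong\BB$, every $M_k(M)$ has the property as well.

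Fix $\epsilon>0$, take $(N,\tau)$ and $u_1,\dots,u_n$ from Lemma~\ref{reduce}, and put $\theta=(4\epsilon n)^{-1/2}$. Proposition~\ref{damp} gives a ucp map $\Phi:L(\F_n)\to N'$ with $\Phi(\lambda(g_i))=\theta Ju_iJ$. Lemma~\ref{models} gives unitaries $Z_i\in\BB$, a ucp map $\Theta:\BB\to L(\F_n)$ with $\Theta(Z_i)=\lambda(g_i)$, and a projection $e\in N$ such that
\[
\tau(e)\ge\frac12\qquad\text{and}\qquad
\Bigl\|\sum_iu_ie\otimes Z_i\Bigr\|_{\min}\le40\sqrt n.
\]

Let $\alpha$ and $\beta$ be as in Definition~\ref{subordinate}. By (T4), the formula
\[
\rho(x\otimes b)=\bigl\langle\beta(x)\Phi(\Theta(b))\Omega,\Omega\bigr\rangle
\]
defines a positive functional on $M_k(M)\odot\BB$. It is left normal, so it is continuous for the minimal norm, and then its norm is $\rho(1)\le1$. Apply it to $\sum_i\alpha(u_ie)\otimes Z_i$. Since $\alpha\otimes\id$ is contractive for the minimal norm,
\[
\theta\,\Bigl|\sum_i\bigl\langle\beta(\alpha(u_ie))Ju_iJ\,\Omega,\Omega\bigr\rangle\Bigr|\le40\sqrt n.
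\]
As $\beta\circ\alpha$ tends to $\id_N$, the $i$th term tends to $\tau(u_ieu_i^*)=\tau(e)$, by \eqref{J}. Therefore $\theta n/2\le40\sqrt n$, that is, $(4\epsilon)^{-1/2}\le80$. This is false for small $\epsilon$.
\end{proof}

\begin{thm}\label{main}
For a $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is nuclear.
\item $A$ is exact and has the LLP.
\item $A$ is locally reflexive and has the LLP.
\end{enumerate}
\end{thm}

\begin{proof}
Nuclear algebras are exact, and they have the LLP by (T2). Thus (1) implies (2), and (2) implies (3) by (T3).

Assume (3), and let $\rho$ be a left normal positive functional on $A^{**}\odot\BB$. Like every positive functional, it is bounded by $\rho(1)$ for the maximal norm. So its restriction to $A\odot\BB$ has norm at most $\rho(1)$ on $A\mx\BB$, and this algebra equals $A\otimes\BB$ by (T2).

Let $V\subset\BB$ be a finite-dimensional subspace. Left normality says that $\rho$ is weak* continuous on $A^{**}\otimes V$. By local reflexivity, its norm there is also at most $\rho(1)$. As $V$ is arbitrary, $\rho$ is continuous for the minimal norm on $A^{**}\odot\BB$. Theorem~\ref{normal} now shows that $A^{**}$ is injective, and (1) follows from (T1).
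\end{proof}

\section{Reduced group algebras}\label{groups}

For a locally reflexive $C^*_r(G)$, the next theorem is a special case of Theorem~\ref{main}. In general the projection $e$ used above is of no help, because it lies in $L(G)$ and need not lie in $C^*_r(G)$. Instead we damp by rank-one matrices in general position, for which the minimal norm can be estimated directly in the regular representation. We recall random rank-one coefficients being used for a similar purpose in recent work on Dixmier's unitarizability problem, and we claim no priority for that device.

\begin{thm}\label{group thm}
For a discrete group $G$, the algebra $C^*_r(G)$ has the LLP if and only if $G$ is amenable.
\end{thm}

\begin{proof}
If $G$ is amenable then $C^*_r(G)$ is nuclear. Suppose that $G$ is not amenable. By Kesten's criterion, some sum of $n_0$ operators $\lambda(s)$ has norm less than $n_0$. Thus it has norm at most $n_0^{1-4a}$ for some $a\in(0,1/4)$. Taking powers, we find for arbitrarily large $n$ elements $s_1,\dots,s_n\in G$, not necessarily distinct, such that
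\[
R:=\Bigl\|\sum_i\lambda(s_i)\Bigr\|\le n^{1-4a}.
\]
Put
\[
d=\lceil n^{1-3a}\rceil\qquad\text{and}\qquad k=\lceil n^{1-2a}\rceil.
\]
For large $n$ we have $2R<d\le n$, and Lemma~\ref{frame} provides unit vectors $\xi_t\in\R^k$, indexed by the letters of $\F_n$, such that
\begin{align}
|\langle\xi_t,\xi_{t'}\rangle|^2&\le1/d&&\text{if }t\ne t',\label{coherent}\\
\textstyle\sum_{t\in I}\xi_t\xi_t^*&\le32&&\text{if }|I|\le d.\label{sparse}
\end{align}
Let $P_t=\xi_t\xi_{t\inv}^*\in M_k$. By Lemma~\ref{models} with $N=\C$, there are unitaries $Z_i\in\BB$ and a ucp map $\Theta:\BB\to L(\F_n)$ with $\Theta(Z_i)=\lambda(g_i)$. We will show that the element
\[
T=\sum_i\lambda(s_i)\otimes(P_{g_i}\otimes Z_i)\in C^*_r(G)\odot(M_k\otimes\BB)
\]
satisfies
\begin{equation}\label{gap}
\|T\|_{\max}\ge n/k\qquad\text{and}\qquad\|T\|_{\min}\le91\sqrt{n/d}+16.
\end{equation}
The first bound grows like $n^{2a}$ and the second like $n^{3a/2}$. Since $M_k\otimes\BB\cong\BB$, the theorem will then follow from (T2).

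For the first inequality, let $N=L(G)$ and $v_i=J\lambda(s_i)J\in N'$. By Fell's absorption principle, $r(v)=R$. Let $\pi:C^*(\F_n)\to N'$ send $g_i$ to $v_i$, and let $\psi$ be the map that Lemma~\ref{bozejko} associates to the $P_t$. If $\zeta=k^{-1/2}\sum_je_j\otimes e_j$, where $(e_j)$ is the standard basis of $\C^k$, then
\[
\omega(x\otimes b)=\langle(x\otimes\psi(b))\zeta,\zeta\rangle=\tr(x^{\mathsf T}\psi(b))
\]
is a state of $M_k\otimes C^*(\F_n)$. Hence $\Psi=(\omega\otimes\pi)\circ(\id\otimes\delta_{\F_n})$ is a ucp map from $M_k\otimes C^*(\F_n)$ to $N'$, and
\[
\Psi(x\otimes w)=\tr(x^{\mathsf T}\psi(w))\,\pi(w)\qquad\text{for }w\in\F_n.
\]
Since $P_{g_i}$ is a real partial isometry of rank one, $\Psi(P_{g_i}\otimes g_i)=v_i/k$.

If $w=t_1\cdots t_m$ is reduced and $m\ge1$, then $t_j\inv\ne t_{j+1}$ for each $j<m$. So \eqref{coherent} gives
\[
\|\psi(w)\|^2=\prod_{j=1}^{m-1}|\langle\xi_{t_j\inv},\xi_{t_{j+1}}\rangle|^2\le d^{1-m}.
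\]
Writing $\tau$ for the trace of $N'$, we get from Lemma~\ref{cogrowth} that
\[
\sum_{w\in\F_n}|\tau(\Psi(1\otimes w))|^2\le1+\sum_{m\ge1}d^{1-m}(2R)^m<\infty.
\]
By Lemma~\ref{descend}, $\Psi$ yields a ucp map on $M_k\otimes L(\F_n)$. Composing it with $\id\otimes\Theta$, we obtain a ucp map $M_k\otimes\BB\to N'$ that takes $P_{g_i}\otimes Z_i$ to $v_i/k$. Now (T4) and \eqref{J} give
\[
\|T\|_{\max}\ge\frac1k\Bigl\|\sum_i\lambda(s_i)v_i\Bigr\|=\frac nk.
\]

For the second inequality in \eqref{gap}, let $\eta$ and $\eta'$ be unit vectors in $\ell^2(G;\C^k\otimes\ell^2)$. For $x\in G$ and $1\le i\le n$ put
\[
f(x,i)=\|(\xi_{g_i\inv}^*\otimes1)\eta(x)\|,\qquad
h(x,i)=\|(\xi_{g_i}^*\otimes1)\eta'(x)\|.
\]
Then
\[
|\langle T\eta,\eta'\rangle|\le\sum_{x,i}f(x,i)\,h(s_ix,i).
\]
By \eqref{sparse}, for fixed $x$ any $d$ of the numbers $f(x,i)^2$ have sum at most $32\|\eta(x)\|^2$. Write $f=f_1+f_2$, where for each $x$ the function $f_1$ keeps $d$ largest values of $f(x,\cdot)$ and $f_2$ keeps the others. With norms taken in $\ell^2(G\times\{1,\dots,n\})$, we have
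\[
\|f_1\|^2\le32,\qquad
\|f\|^2\le32\Bigl\lceil\frac nd\Bigr\rceil\le\frac{64n}d,\qquad
f_2(x,i)\le\sqrt{\frac{32}d}\,\|\eta(x)\|.
\]
Decompose $h=h_1+h_2$ in the same way. The map $(x,i)\mapsto(s_ix,i)$ is a bijection, so the Cauchy-Schwarz inequality yields
\begin{align*}
|\langle T\eta,\eta'\rangle|
&\le\|f_1\|\|h\|+\|f_2\|\|h_1\|+\frac{32}d\sum_{x,i}\|\eta(x)\|\,\|\eta'(s_ix)\|\\
&\le2\sqrt{2048\,n/d}+32R/d\\
&\le91\sqrt{n/d}+16.\qedhere
\end{align*}
\end{proof}

\begin{q}
Is $C^*_r(G)$ a test algebra for every nonamenable group $G$? Theorem~\ref{Ep test} needs a free subgroup. For general $G$, Theorem~\ref{group thm} shows that $(\BB,C^*_r(G))$ is not a nuclear pair, but its proof uses the ucp map from $\BB$ to $L(\F_n)$.
\end{q}

\begin{q}
Let $E$ be a large ideal of $B(G)$ other than $B(G)$ itself. Must $C^*_E(G)$ fail the LLP? The lower bound in \eqref{gap} persists for $C^*_E(G)$, whereas our proof of the upper bound is specific to the regular representation.
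\end{q}

\appendix

\section{Random matrix lemmas}\label{random}

The moment estimate in the first lemma is of a standard kind; compare \cite{HT99}. Exactness of the coefficient algebra is used there to pass from moments to norms. Here we cut by a projection instead.

\begin{lem}\label{models}
Let $u_1,\dots,u_n$ be unitaries in a tracial von Neumann algebra $(N,\tau)$. There are unitaries $Z_1,\dots,Z_n\in\BB$, a ucp map $\Theta:\BB\to L(\F_n)$ with $\Theta(Z_i)=\lambda(g_i)$, and a projection $e\in N$ with $\tau(e)\ge1/2$, such that
\[
\Bigl\|\sum_iu_ie\otimes Z_i\Bigr\|_{\min}\le40\sqrt n.
\]
\end{lem}

\begin{proof}
Let $Y,Y_1,\dots,Y_n$ be independent $d\times d$ matrices whose entries are independent centered complex Gaussians of variance $1/d$. Wick's formula gives
\[
\EE\tr(Y_{i_1}^*Y_{j_1}\cdots Y_{i_d}^*Y_{j_d})
=\sum_\sigma c_\sigma\prod_{l=1}^d\delta_{i_l,j_{\sigma(l)}},
\]
where $\sigma$ runs over the permutations of $\{1,\dots,d\}$ and the numbers $c_\sigma\ge0$ do not depend on the indices. Taking all indices equal shows that $\sum_\sigma c_\sigma=\EE\tr|Y|^{2d}$. For each $\sigma$ exactly $n^d$ choices of indices contribute, and every word in the $u_i$ has trace of modulus at most $1$. Hence
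\begin{equation}\label{wick}
\EE(\tau\otimes\tr)\Bigl|\sum_iu_i\otimes Y_i\Bigr|^{2d}\le n^d\,\EE\|Y\|^{2d}\le(200n)^d.
\end{equation}
For the last inequality, take a $1/2$-net of at most $25^d$ points in the unit sphere of $\C^d$. Then $\|Y\|\le2\max\|Yx\|$ over the net, and for a unit vector $x$ we have $\EE\|Yx\|^{2d}=d(d+1)\cdots(2d-1)/d^d\le2^d$.

In the polar decomposition $Y_i=U_i|Y_i|$, the $U_i$ are independent Haar unitaries, and they are independent of the $|Y_i|$. By unitary invariance, $\EE|Y_i|=\chi1$ for a scalar $\chi$. Since $\EE\tr|Y|^2=1$ and $\EE\tr|Y|^4=2$, H\"older's inequality gives $\chi^2\ge1/2$. Put $S=\sum_iu_i\otimes U_i$. Then $\chi S$ is the conditional expectation of $\sum_iu_i\otimes Y_i$ given the $U_i$, so \eqref{wick} and Jensen's inequality imply
\[
\EE(\tau\otimes\tr)|S|^{2d}\le(400n)^d.
\]
Let $q$ be the spectral projection of $|S|$ for $(40\sqrt n,\infty)$. Then $\EE(\tau\otimes\tr)(q)\le4^{-d}$. Therefore
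\begin{equation}\label{outlier}
(\tau\otimes\tr)(q)\le2^{-d}
\end{equation}
with probability at least $1-2^{-d}$.

Suppose that \eqref{outlier} holds, and let $e_{11},\dots,e_{dd}$ be the diagonal matrix units. The right support of $q(1\otimes e_{ll})$ has the form $p_l\otimes e_{ll}$ for a projection $p_l\in N$. It is equivalent to a subprojection of $q$, so $\tau(p_l)\le d\,2^{-d}$. Thus $p=\bigvee_lp_l$ satisfies $q((1-p)\otimes1)=0$, and we have
\begin{equation}\label{cut}
\tau(p)\le d^22^{-d}\qquad\text{and}\qquad\|S((1-p)\otimes1)\|\le40\sqrt n.
\end{equation}

By Voiculescu's asymptotic freeness theorem \cite{Voi}, for each nontrivial $w\in\F_n$ the trace $\tr w(U_1,\dots,U_n)$ tends to $0$ in probability as $d\to\infty$. So we can choose sizes $d_j$ with $\sum_jd_j^22^{-d_j}\le1/2$, unitaries $U_i^{(j)}\in M_{d_j}$, and projections $p^{(j)}\in N$, such that \eqref{cut} holds for each $j$ and
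\[
|\tr w(U_1^{(j)},\dots,U_n^{(j)})|\le1/j\qquad\text{whenever }1\le|w|\le j.
\]
Put $e=1-\bigvee_jp^{(j)}$ and $Z_i=\bigoplus_jU_i^{(j)}\in\prod_jM_{d_j}\subset\BB$. The assertions about $\tau(e)$ and the norm follow from \eqref{cut}. The limit of the normalized traces along a free ultrafilter is a tracial state of $\prod_jM_{d_j}$ to which Lemma~\ref{expect} applies. Composing the resulting map with the conditional expectation $\BB\to\prod_jM_{d_j}$ gives $\Theta$.
\end{proof}

The second lemma is a weak form of the restricted isometry property of random matrices; compare \cite{CT}.

\begin{lem}\label{frame}
Let $d=d(n)\le n$ and $k=k(n)$ be positive integers such that $(d\log n)/k\to0$. For all large $n$ there are $2n$ unit vectors $\xi_t\in\R^k$ satisfying \eqref{coherent} and \eqref{sparse}.
\end{lem}

\begin{proof}
Choose all coordinates independently and uniformly from $\{\pm k^{-1/2}\}$. By Hoeffding's inequality, \eqref{coherent} fails with probability at most $8n^2\exp(-k/(2d))$, which tends to $0$.

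For a unit vector $x\in\R^k$, the variable $X_t=\sqrt k\,\langle\xi_t,x\rangle$ satisfies $\EE\exp(sX_t)\le\exp(s^2/2)$ for all real $s$. Integrating in $s$ against a centered Gaussian of variance $1/2$ gives $\EE\exp(X_t^2/4)\le\sqrt2$. So for a set $I$ of $d$ indices, the probability that $\sum_{t\in I}\langle\xi_t,x\rangle^2>8$ is at most $2^{d/2}\exp(-2k)$. There are at most $(2n)^d$ such sets, and the unit sphere has a $1/2$-net of at most $5^k$ points. Since $\log5<2$,
\[
(2n)^d\,5^k\,2^{d/2}\exp(-2k)\to0.
\]
Hence, with probability tending to $1$, each of the maps $x\mapsto(\langle\xi_t,x\rangle)_{t\in I}$ has norm at most $2\sqrt8$. This is \eqref{sparse}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Boz} M.~Bo\.zejko, \emph{Positive-definite kernels, length functions on groups and a noncommutative von Neumann inequality}, Studia Math. \textbf{95} (1989), 107--118.

\bibitem{BG} N.~P. Brown and E.~Guentner, \emph{New $C^*$-completions of discrete groups and related spaces}, Bull. Lond. Math. Soc. \textbf{45} (2013), 1181--1193.

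\bibitem{BO} N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math., vol.~88, Amer. Math. Soc., 2008.

\bibitem{CT} E.~J. Cand\`es and T.~Tao, \emph{Decoding by linear programming}, IEEE Trans. Inform. Theory \textbf{51} (2005), 4203--4215.

\bibitem{CE} M.-D. Choi and E.~G. Effros, \emph{The completely positive lifting problem for $C^*$-algebras}, Ann. of Math. \textbf{104} (1976), 585--609.

\bibitem{Coh} J.~M. Cohen, \emph{Cogrowth and amenability of discrete groups}, J. Funct. Anal. \textbf{48} (1982), 301--309.

\bibitem{Con} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{CHH} M.~Cowling, U.~Haagerup, and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem{EH} E.~G. Effros and U.~Haagerup, \emph{Lifting problems and local reflexivity for $C^*$-algebras}, Duke Math. J. \textbf{52} (1985), 103--128.

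\bibitem{EL} E.~G. Effros and E.~C. Lance, \emph{Tensor products of operator algebras}, Adv. Math. \textbf{25} (1977), 1--34.

\bibitem{GL} D.~Gaboriau and R.~Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009), 533--540.

\bibitem{H79} U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{H85} U.~Haagerup, \emph{Injectivity and decomposition of completely bounded maps}, Lecture Notes in Math., vol.~1132, Springer, 1985, pp.~170--222.

\bibitem{HT99} U.~Haagerup and S.~Thorbj\o rnsen, \emph{Random matrices and $K$-theory for exact $C^*$-algebras}, Doc. Math. \textbf{4} (1999), 341--450.

\bibitem{HT05} U.~Haagerup and S.~Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. \textbf{162} (2005), 711--775.

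\bibitem{MIP} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{graded} S.~Kaliszewski, M.~B. Landstad, and J.~Quigg, \emph{Exotic group $C^*$-algebras in noncommutative duality}, New York J. Math. \textbf{19} (2013), 689--711.

\bibitem{KLQ} S.~Kaliszewski, M.~B. Landstad, and J.~Quigg, \emph{Coaction functors}, Pacific J. Math. \textbf{284} (2016), 147--190.

\bibitem{Kav} A.~S. Kavruk, \emph{On a non-commutative analogue of a classical result of Namioka and Phelps}, J. Funct. Anal. \textbf{269} (2015), 3282--3303.

\bibitem{Kir} E.~Kirchberg, \emph{On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras}, Invent. Math. \textbf{112} (1993), 449--489.

\bibitem{Lan} E.~C. Lance, \emph{On nuclear $C^*$-algebras}, J. Funct. Anal. \textbf{12} (1973), 157--176.

\bibitem{Oka} R.~Okayasu, \emph{Free group $C^*$-algebras associated with $\ell_p$}, Internat. J. Math. \textbf{25} (2014), 1450065.

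\bibitem{Oza} N.~Ozawa, \emph{About the QWEP conjecture}, Internat. J. Math. \textbf{15} (2004), 501--530.

\bibitem{PisSim} G.~Pisier, \emph{A similarity degree characterization of nuclear $C^*$-algebras}, Publ. Res. Inst. Math. Sci. \textbf{42} (2006), 691--704.

\bibitem{PisWEP} G.~Pisier, \emph{A non-nuclear $C^*$-algebra with the weak expectation property and the local lifting property}, Invent. Math. \textbf{222} (2020), 513--544.

\bibitem{PisBook} G.~Pisier, \emph{Tensor products of $C^*$-algebras and operator spaces: the Connes-Kirchberg problem}, Cambridge Univ. Press, 2020.

\bibitem{Pow} R.~T. Powers, \emph{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. \textbf{42} (1975), 151--156.

\bibitem{RW} Z.-J. Ruan and M.~Wiersma, \emph{On exotic group $C^*$-algebras}, J. Funct. Anal. \textbf{271} (2016), 437--453.

\bibitem{Tak} M.~Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

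\bibitem{Voi} D.~Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991), 201--220.

\bibitem{Was} S.~Wassermann, \emph{On tensor products of certain group $C^*$-algebras}, J. Funct. Anal. \textbf{23} (1976), 239--254.

\bibitem{ZD} Y.~Zhao and Z.~Dong, \emph{A locally reflexive and nonexact reduced group $C^*$-algebra}, arXiv:2612.04945.

\end{thebibliography}

\end{document}
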